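\documentclass[a4paper,10pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}
\def\qed{\hfill $\square$}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1}\ }

\title{Strange nonchaotic attractors emanating\\ from a limit cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A self-sustained oscillator driven by a weak force may lock to the rhythm of that force. For periodic forces the perturbation theory of this phenomenon goes back to Malkin \cite{malkin} and Loud \cite{loud}. One takes a system $\dot x=f(x)$ with an exponentially attracting closed orbit $\Gamma$ and adds a small resonant term. The periodic responses are then located by the zeros of a scalar function $M$. Makarenkov and Ortega \cite{mo} proved that for analytic systems this description does not depend on multiplicities. If $M\not\equiv0$ there are finitely many responses, and each change of sign of $M$ produces one whose stability is decided by the direction of the change.

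The simplest forces that are not periodic have two frequencies,
\begin{equation}\label{pert}
\dot x=f(x)+g(\varphi+\omega t,x),\qquad \varphi\in\T^2,\quad \T=\R/2\pi\Z .
\end{equation}
We always assume that $\omega\in\R^2$ is Diophantine: $|k\cdot\omega|\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all $k\in\Z^2\setminus\{0\}$. The motion along $\Gamma$ is modelled by a phase equation
\begin{equation}\label{phase}
\dot\theta=F(\varphi+\omega t,\theta),\qquad F:\T^2\times\T\to\R,
\end{equation}
where $F$ is close to the frequency $\rho$ of the cycle. The basic question is whether a locked oscillator has a quasi-periodic response.

For general forcing the answer is negative. Solutions may synchronize exponentially on an invariant graph which is only measurable, a \emph{strange nonchaotic attractor} \cite{gopy}. The first examples, due to Millionshchikov \cite{mill} and Vinograd \cite{vin}, use specially constructed frequencies; see \cite{ot} for a related failure of the method of upper and lower solutions. With Diophantine frequencies such attractors were obtained by Herman \cite{herman}, Young \cite{young}, Bjerkl\"ov \cite{bj}, J\"ager \cite{jager} and Fuhrmann \cite{fuhr}. Their systems are far from rigid rotations.

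For weak analytic forcing the known results point the other way. Equation (\ref{phase}) is conjugate to a rigid rotation if its rotation number is Diophantine with respect to $\omega$ \cite{herman,kwyz}. At a fixed resonance there are quasi-periodic responses even when the zeros of the bifurcation function are degenerate \cite{cg,clw}. In these theorems the admissible size of the forcing depends on the rotation number or on the resonance. If $F$ has degree one in $\theta$, however, (\ref{phase}) is the projectivization of a linear system. The theorem of Eliasson \cite{eli} (see also \cite{hy}) then gives a single threshold, below which every locked equation has a quasi-periodic solution. To our knowledge it was not known whether such a threshold exists for general $F$.

The purpose of this paper is to prove that it does not. For every Diophantine $\omega$, strange nonchaotic attractors occur arbitrarily close to every rigid rotation, in every analytic norm. They occur in an open set of one-parameter families, and they can be made to emanate from any exponentially attracting analytic limit cycle. The oscillator is then locked and almost all its motions synchronize, but none of them is almost periodic. So Eliasson's theorem has no nonlinear version, and the conclusions of \cite{mo} do not extend to two frequencies uniformly in the resonance. The result may also be seen as an analytic counterpart, for forced systems, of the theorem of Newhouse, Ruelle and Takens \cite{nrt}. Our forcing terms are constructed: we make no claim about a forcing of prescribed shape, or about the measure of the set of parameters involved.

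The proof has three ingredients. First, the phase is made to pass through a narrow bottleneck. Return maps of this kind are classical near a saddle-node \cite{npt}. Here the passage time is tuned so that the return map is driven by a very slow rotation, although $\omega$ is fixed. Second, the slow drift carries an attracting curve close to a repelling one, as for the canards of \cite{gi}. A minimization over a ball of analytic perturbations makes their contact nondegenerate, at a cost much smaller than the accumulated contraction. No splitting has to be computed. Third, a multiscale induction of the type introduced in \cite{young,bj} and developed in \cite{jager,fuhr} turns the contact into a strange attractor. We give this induction in full.

Section~\ref{two} introduces the phase and the return map. Section~\ref{three} contains the main Theorem, its consequence for limit cycles and an example, and reduces the Theorem to three Lemmas. These are proved in Section~\ref{four}.

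\section{The phase and its return map}\label{two}

Let $f$ be a real analytic vector field on an open subset of $\R^n$. Assume that it has a closed orbit $\Gamma=\{x_0(t)\}$ of minimal period $2\pi/\rho$, with $n-1$ Floquet multipliers inside the unit disc. Denote its region of attraction by $\mathcal A$. The following fact is well known (compare \cite{guck}).

\begin{lemma}\label{iso}
There is a real analytic map $\Theta:\mathcal A\to\T$ such that $\Theta(x_0(t))=\rho t$ and $D\Theta\cdot f=\rho$.
\end{lemma}

\noindent{\bf Proof.} Take an analytic section through $x_0(0)$, with return map $\Pi$ and return time $T$. In a suitable norm $\Pi$ contracts a complex neighborhood of $x_0(0)$. Hence $\Theta=-\sum_{j\ge0}(\rho\,T\circ\Pi^j-2\pi)$ is analytic on the section. It satisfies $\Theta\circ\Pi=\Theta+\rho T-2\pi$, and so it extends along the orbits. \qed

\medskip
Given $F$ with $|F-\rho|<\rho/2$, put
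\begin{equation}\label{g}
g(\varphi,x)=\left(\rho^{-1}F(\varphi,\Theta(x))-1\right)f(x).
\end{equation}
The solutions of (\ref{pert}) in $\mathcal A$ are then reparametrized orbits of $f$. The function $\theta(t)=\Theta(x(t))$ solves (\ref{phase}), and $x(t)-x_0(\theta(t)/\rho)\to0$ exponentially.

Next we describe a return map for (\ref{phase}) when $F>0$. After a reflection of $\varphi_2$ and a change of the unit of time, $\omega=(\gamma,1)$. After a time translation, $\varphi=(y,0)$. Fix $\nu>0$. Let $q$ run over the infinitely many positive integers for which
$$2\pi q\gamma\equiv\beta\pmod{2\pi}\qquad\text{with}\qquad 0<\beta<2\pi/q .$$
Define $\mu>0$ by $\nu q\sqrt{\mu(1+\mu)}=1$, and set
$$H(\theta)=\frac1{\nu(\mu+\cos^2(\theta/2))},\qquad h(\theta)=\int_0^\theta H .$$
Then $h(\theta+2\pi)=h(\theta)+2\pi q$. We write $F=1/(H+G)$, take $\theta$ as independent variable and put $\xi=t-h(\theta)$. The equation becomes
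\begin{equation}\label{xi}
\frac{d\xi}{d\theta}=G(y+\gamma t,\,t,\,\theta),\qquad t=\xi+h(\theta).
\end{equation}
Let $P_y$ be the map $\xi(-\pi)\mapsto\xi(\pi)$. It is an increasing diffeomorphism of $\R$, and $P_y(\xi)$ increases with $G$. Replacing $\theta$ by $\theta+2\pi$ in (\ref{xi}) amounts to replacing $y$ by $y+\beta$. So the values $\xi_n=\xi(2\pi n-\pi)$ form an orbit of the skew product
$$y_{n+1}=y_n+\beta,\qquad \xi_{n+1}=P_{y_n}(\xi_n).$$
We write $P^n_y$ for the map $\xi_0\mapsto\xi_n$ with $y_0=y$, and $P'$ for the derivative in $\xi$. Notice that
\begin{equation}\label{deck}
P_{y+2\pi}=P_y,\qquad P_{y-2\pi\gamma}(\xi+2\pi)=P_y(\xi)+2\pi .
\end{equation}

The function $h$ enters (\ref{xi}) only as a translation of the argument of $G$. Hence, for $G$ in a bounded subset of $C^3(\T^3)$, the derivatives of $P_y^{\pm1}(\xi)$ of orders one to three are bounded uniformly in $q$. As $q\to\infty$ we have $h\to h_\infty=(2/\nu)\tan(\theta/2)$ on $(-\pi,\pi)$. By dominated convergence, $P_y(\xi)$ converges in $C^1$ to the map $S_y(\xi)$ obtained from (\ref{xi}) with $h_\infty$ in place of $h$. Thus the fibre maps have a limit while the rotation $\beta$ tends to zero.

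\section{Main result and an example}\label{three}

The Lyapunov exponent of a solution of (\ref{phase}) is the forward time average of $\partial_\theta F$ along it. We say that $F\in C^3(\T^3)$ is \emph{strangely locked} if the following properties hold.
\begin{itemize}
\item[(i)] There is $\Omega\in\mathbb Q\,\omega_1+\mathbb Q\,\omega_2$ such that $\theta(t)-\Omega t$ is bounded on $\R$ for every $\varphi$ and every solution.
\item[(ii)] There are an integer $q\ge1$ and a number $\chi<0$ such that, for almost every $\varphi$, the equation has $q$ solutions (modulo $2\pi$) with Lyapunov exponent $\chi$. All solutions, with $q$ exceptions, converge exponentially to one of these as $t\to+\infty$.
\item[(iii)] The flow on $\T^3$ has a unique minimal set. It contains an orbit along which
$$\limsup_{T\to+\infty}\frac1T\int_{-T}^0\partial_\theta F\,dt<0<\liminf_{T\to+\infty}\frac1T\int_0^T\partial_\theta F\,dt .$$
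\end{itemize}
By (iii), no compact invariant set is uniquely ergodic. In particular \emph{there is no solution, for any $\varphi$, such that $e^{i\theta(t)}$ is almost periodic}, and the attractor in (ii) is not a continuous invariant torus.

Let $\Sigma_\sigma$ be the set of points of $\mathbb C^3$ whose coordinates have imaginary parts of modulus at most $\sigma$.

\begin{theorem}\label{main}
Let $\omega\in\R^2$ be Diophantine, and let $\rho\in\R$, $\sigma>0$, $\eps>0$. Then there is a strangely locked real trigonometric polynomial $F$ with
$$|F-\rho|<\eps\quad\text{on }\Sigma_\sigma .$$
Moreover, there is a continuous path $F_a$, $a\in[0,1]$, of trigonometric polynomials satisfying this inequality, such that every continuous path in $C^3(\T^3)$ sufficiently close to it contains a strangely locked function.
\end{theorem}

\begin{theorem}\label{cycle}
Let $f$, $\Gamma$, $\mathcal A$ be as in Section~\ref{two} and let $\omega$ be Diophantine. There is a complex neighborhood $\mathcal N$ of $\T^2\times\Gamma$ with the following property. For every $\eps>0$ there is a real analytic $g$ on $\T^2\times\mathcal A$, with $|g|<\eps$ on $\mathcal N$, such that (\ref{pert}) has no almost periodic solution in $\mathcal A$. At the same time the phases $\Theta(x(t))$ of all solutions satisfy (i). For almost every $\varphi$, finitely many solutions attract exponentially all those starting in $\mathcal A$ outside finitely many level sets of $\Theta$.
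\end{theorem}

\noindent{\bf Proof.} Take $\mathcal N$ on which $f$ and $e^{\pm i\Theta}$ are holomorphic and bounded, and define $g$ by (\ref{g}) with $F$ from Theorem~\ref{main}. All solutions tend to $\Gamma$, so an almost periodic one would lie on $\Gamma$ and $e^{i\Theta(x(t))}$ would be almost periodic. The other assertions follow from (i) and (ii). \qed

\medskip
As an example consider the planar system
$$\dot z=(1-|z|^2)z+iz\left(1+Q(\varphi+\omega t,z,\overline z)\right),\qquad z\in\mathbb C,$$
where $Q$ is a real valued polynomial in $z,\overline z$ whose coefficients are trigonometric polynomials in $\varphi$. The modulus of every nonzero solution tends monotonically to $1$. On the unit circle we obtain (\ref{phase}) with $F=1+Q(\varphi,e^{i\theta},e^{-i\theta})$. By Theorem~\ref{main} we can choose $Q$, with the sum of the moduli of all its coefficients arbitrarily small, so that this equation is strangely locked. The only almost periodic solution is then the unstable equilibrium $z=0$. This cannot happen for a locked equation if the force is periodic, or if $Q$ is small in an analytic norm and has degree one.

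\medskip
The proof of Theorem~\ref{main} rests on three lemmas, in which $\nu$ and $\sigma$ are fixed. The first provides limit maps with an attracting and a repelling branch of fixed points. One pair of branches disappears at the same value of $y$ at which the next pair appears above it.

\begin{lemma}\label{model}
There are a real trigonometric polynomial $G_0$, a number $\delta>0$ and continuous functions $\alpha_\pm:[0,2\pi]\to(-1.7,1.7)$ with the following properties. We have $|G_0|<1/2$ on $\Sigma_{2\sigma}$, while $|G_0|<1/200$ and $2\pi|\omega\cdot\partial_\varphi G_0|<1/2$ on $\T^3$. The maps $S_y$ associated to $G_0$ satisfy:
\begin{itemize}
\item[(a)] $S_y(\xi)>\xi+2\delta$ if $1.7\le|\xi|\le2\pi-1.7$, and also if $|y|\le1/2$ and $|\xi|\le0.4$;
\item[(b)] $\alpha_-(0)=\alpha_+(0)>1/2$, $\alpha_-(2\pi)=\alpha_+(2\pi)<-1/2$, and $\alpha_-<\alpha_+$ on $(0,2\pi)$;
\item[(c)] for $0<y<2\pi$ and $|\xi|\le2$, $S_y(\xi)-\xi$ is negative on $(\alpha_-,\alpha_+)$ and positive outside $[\alpha_-,\alpha_+]$, and $S_y'(\alpha_-)<1<S_y'(\alpha_+)$.
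\end{itemize}
\end{lemma}

In Section~\ref{four} we shall fix a number $\lambda>0$ and a bounded open neighborhood $\U$ of $G_0$ in $C^3(\T^3)$ such that the next two lemmas hold for all large $q$. For $G\in\U$, the inequality (a) will hold for $P_y$ with $\delta$ in place of $2\delta$. Put $\zeta=e^{-\lambda/\beta}$. For an integer $M\ge0$ let $n=\lfloor(2M+1)\pi/\beta\rfloor$ and
$$w_M(y)=P^n_{y-n\beta}(-2),\qquad u_M(y)=(P_y^n)^{-1}(2),\qquad D_M=u_M-w_M .$$
A continuous path $G_a\in\U$, $a\in[0,1]$, is called \emph{critical} if for some $y_*\in[-\beta,\beta]$, with
$$I=[y_*-\beta/2,\,y_*+\beta/2],\qquad I_0=[y_*-\zeta^{1/10},\,y_*+\zeta^{1/10}],$$
the following open conditions hold:
\begin{itemize}
\item[(C1)] for all $a$, $D_0''>\zeta^{1/10}$ on $I_0$ and $D_0>2\zeta$ on the closure of $I\setminus I_0$;
\item[(C2)] $D_0>2\zeta$ on $I$ for $a=0$, and $D_0(y_*)<0$ for $a=1$.
\end{itemize}

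\begin{lemma}\label{contact}
There is a critical path, continuous in the supremum norm of $\Sigma_{2\sigma}$, which consists of real analytic functions with $|G_a|<1$ on $\Sigma_{2\sigma}$.
\end{lemma}

\begin{lemma}\label{scales}
Every critical path contains a function $G$ with the following properties. Over each $y$ there are complete orbits contained in $|\xi|\le2$. Let $W(y)\le U(y)$ be the lowest and the highest.
\begin{itemize}
\item[(a)] There is $y_\infty$ with $W(y_\infty)=U(y_\infty)$. Along the orbit of this point both $(P^n)'$ and $(P^{-n})'$ grow exponentially as $n\to+\infty$.
\item[(b)] For almost every $y$ we have $W(y)<U(y)$, and every orbit with $-2\le\xi_0<U(y)$ converges exponentially to that of $W(y)$. Moreover $\int_0^{2\pi}\log P_y'(W(y))\,dy<0$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof of Theorem~\ref{main}.}
\step{Step 1.} Reduction to $\rho=0$.

Choose $k\in\Z^2$ with $|k\cdot\omega-\rho|<\eps/2$. The function $k\cdot\omega+\widetilde F(\varphi,\theta-k\cdot\varphi)$ is strangely locked whenever $\widetilde F$ is. After enlarging $\sigma$ and halving $\eps$ we may therefore assume $\rho=0$. We also normalize $\omega=(\gamma,1)$.

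\step{Step 2.} Construction of the path.

Take $\nu$ so small that $|1/H|<\min(\eps,1)/4$ on $\Sigma_{2\sigma}$ for all $\mu\le1$. Fix a large $q$ and the path of Lemma~\ref{contact}. The functions $1/(H+G_a)$ are positive on $\T^3$, and holomorphic with modulus less than $\eps/2$ on $\Sigma_{2\sigma}$. Their Fourier series converge on $\Sigma_\sigma$ and in $C^3$, uniformly in $a$. Let $F_a$ be a truncation of high order. For this path and for all paths near it, $1/F_a-H$ is critical. It remains to show that $F=1/(H+G)$ is strangely locked when $G$ is given by Lemma~\ref{scales}.

\step{Step 3.} Verification of (i)--(iii).

By (\ref{deck}) each strip $|\xi-2\pi j|\le2$ carries a copy of the dynamics of the strip $|\xi|\le 2$. Every orbit is trapped between two complete orbits lying in such strips. So $\xi$ is bounded, $t=q\theta+O(1)$, and (i) holds with $\Omega=1/q$.

An orbit cannot leave a strip downwards. If it starts above $U$ it leaves the strip upwards, crosses the gap by Lemma~\ref{model}(a), and enters the next strip below the copy of $W$. Lemma~\ref{scales}(b) then shows that, for almost every $y$, all orbits except the copies of $U$ converge exponentially to copies of $W$. Adding $2\pi$ to a solution $\theta(t)$ shifts the index of the strip by $q$, so there are $q$ copies modulo $2\pi$. The variations of a solution in the two descriptions are related by $\delta\theta=-F\,\delta\xi$, and $F$ lies between positive constants. With the ergodic theorem this gives (ii).

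Finally, the limit set of any forward orbit is a compact invariant subset of one strip. It projects onto $\T$, because $\beta/2\pi$ is irrational. Hence it contains the copy of the point in Lemma~\ref{scales}(a). Thus every nonempty compact invariant subset of $\T^3$ contains the orbit of that point, and (iii) follows. \qed

\section{Proofs of the Lemmas}\label{four}

\noindent{\bf Proof of Lemma~\ref{model}.} Consider the strictly convex function
$$E(y,t)=(y-\pi)^2/\pi^2+16\,(t-1+y/\pi)^2-1 .$$
The ellipse $\{E\le1/2\}$ lies in $|t|<1.6$, $-0.8<y<2\pi+0.8$. It meets $|y|\le0.8$ only where $t>0.45$, and $|y-2\pi|\le0.8$ only where $t<-0.45$. So it is embedded in $\T^2$ by $(y,t)\mapsto(y+\gamma t,t)$. Let $V$ be a smooth function on $\T^2$ which equals $E$ on the image of $\{E\le1/4\}$, is at least $1/4$ elsewhere, and equals $1/3$ off the image of $\{E\le 1/2\}$.

Take a smooth function $\chi_0$ supported in $(-1,1)$ with integral $1$. Let $G_1$ be a trigonometric polynomial which is $C^2$-close to $V(\varphi-\omega h_\infty(\theta))\chi_0(\theta)$. Consider $G=s(G_1+a/2\pi)$ with $|a|\le1/10$. If the approximation is good and $s>0$ is small, then $(S_y(\xi)-\xi)/s$ is as close as we wish in $C^2$ to $V(y+\gamma\xi,\xi)+a$. The set where it is nonpositive therefore consists of the copies of one oval, near which the function is strictly convex.

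The projection of this oval on the $y$-axis has a length which depends continuously on $a$. It exceeds $2\pi$ for $a=-1/10$ and is less than $2\pi$ for $a=1/10$. Choose $a$ so that the length is $2\pi$. The oval is then close to $\{E\le0\}$, and after a small translation of $\varphi_1$ its projection is $[0,2\pi]$. Let $\alpha_\pm$ describe its upper and lower boundary, and put $\delta=s/8$. The bounds on $G_0=G$ hold for small $s$. \qed

\bigskip
\noindent{\bf Constants and preliminary estimates.} On $(0,2\pi)$ define
$$m=\tfrac12(\alpha_-+\alpha_+),\qquad \ell=\min\{-\log S_y'(\alpha_-),\ \log S_y'(\alpha_+)\}>0,$$
and extend these functions periodically. The letter $C$ denotes constants depending only on $\gamma,\nu,\sigma,G_0$. We make the following choices, in this order.
\begin{itemize}
\item $\Lambda\in(0,1)$ is such that the integrals of $\ell$ over $[\pi/2,\pi]$ and $[\pi,3\pi/2]$ exceed $12\Lambda$.
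\item $b>0$ is small enough for finitely many conditions of the form $Cb\le\Lambda$.
\item $\lambda\in(0,\Lambda)$ is such that the integrals of $\ell$ over $[b/2,b]$ and $[2\pi-b,2\pi-b/2]$ exceed $6\lambda$.
\item $r\in(0,b/2)$ is small enough for finitely many conditions $Cr\le\lambda/100$. Also $m>1/2$ on $(0,2r]$ and $m<-1/2$ on $[2\pi-2r,2\pi)$.
\end{itemize}
Then we choose $\U$, and finally $q$ is taken large. We put $K=e^{r/\beta}$. For large $q$, powers of $1/\beta$ and constants depending on $r$ are smaller than $K$. Each of the powers $K^C$ that will appear is at most $\zeta^{-1/100}$.

For $\U$ small and $q$ large we have $|G|<1/100$ and $2\pi|\omega\cdot\partial_\varphi G|<1$, so that $|P_y(\xi)-\xi|<0.07$ and $|\log P'|\le1$. Moreover, there is $n_r$ such that the following holds as long as $y_n$ stays in $[r,2\pi-r]$ modulo $2\pi$:
\begin{itemize}
\item[(A)] $P_y(m(y))<m(y+\beta)$. An orbit in $[-2,m]$ satisfies $\log P'\le-\ell/2$ after its first $n_r$ steps. An orbit in $[m,2]$ satisfies $\log P'\ge\ell/2$ before its last $n_r$ steps.
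\end{itemize}
Indeed, $S_y(m)<m$. The iterates of $S_y$ shrink $[-2,m]$ to $\alpha_-$, and those of $S_y^{-1}$ shrink $[m,2]$ to $\alpha_+$, uniformly for $y\in[r,2\pi-r]$. Fix a sufficient number $n_r$ of iterates and use the convergence $P\to S$, $\beta\to0$.

\emph{Zone} $j$ consists of the steps with $y_n\in[2\pi j,2\pi(j+1)]$. A bounded number of steps at its ends will not matter. Its \emph{early time} is the first with $y_n\ge2\pi j+b$, and its \emph{late time} is the last with $y_n\le2\pi(j+1)-b$. An orbit is \emph{low} in the zone if $\xi\le m$ at the early time, and \emph{high} if $\xi\ge m$ at the late time. By (A), a low orbit is not high.

By a \emph{product} we mean a product of the numbers $P'$ over consecutive steps of an orbit. The product over a whole zone lies between $e^{-7/\beta}$ and $e^{7/\beta}$. From (A) we get two estimates.
\begin{itemize}
\item[(Z1)] If an orbit in $\xi\ge-2$ is low in a zone, all products inside the zone are at most $e^{2b/\beta}$. The product over each half of the zone is at most $e^{-4\Lambda/\beta}$. The same holds in the second half for an orbit which is in $[-2,m]$ at the middle of the zone. For such an orbit all products from the middle on are at most $K^2$.
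\item[(Z2)] If an orbit is in $[-2,m]$ at the late time of zone $-1$, its product from that time until it reaches $y$, $|y|\le3\beta$, is at most $\zeta/8$. So over $y$ these orbits fill an interval of length at most $\zeta/2$, which contains $w_0(y)$.
\end{itemize}
These statements, and those derived from them, have mirror images. In these, time is reversed and $P$, ``low'', ``late'', $-2$, $w$ are replaced by $P^{-1}$, ``high'', ``early'', $2$, $u$.

We shall also use a form of the chain rule.
\begin{itemize}
\item[(E)] Suppose that all products along $n$ steps of an orbit are at most $B\ge1$. Then the derivatives of orders one to three of the final position, with respect to $y$ and the initial position $z$, are at most $(CnB)^C$. Those involving $z$ are at most $(CnB)^C$ times the full product.
\end{itemize}
In fact each derivative solves a linear recurrence with coefficient $P'$, forced by a polynomial in derivatives of lower order. The derivative in $z$ is $\exp\sum\log P'$, and differentiating this expression gives the last assertion. The same bounds hold for derivatives with respect to parameters on which $P$ depends with bounded derivatives.

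\bigskip
\noindent{\bf Proof of Lemma~\ref{contact}.} Let $\HH$ be the Hilbert space of real functions on $\T^3$ with norm $\|Q\|^2=\sum|\widehat Q_k|^2e^{6\sigma|k|_1}$. It embeds compactly in $C^4(\T^3)$ and continuously in the bounded holomorphic functions on $\Sigma_{2\sigma}$. Fix $a_r\in(0,1/8)$ such that $G_0+a\in\U$ for $|a|\le2a_r$. Write $D(y,a,Q)$ for the function $D_0(y)$ associated to $G_0+a+Q$. By (Z1), (E) and their mirror images, its derivatives of orders one to three are at most $K^{C_0}$ for $|y|\le3\beta$, $|a|\le2a_r$ and small $Q\in\HH$. The constant $C_0$ will be enlarged in Step~2. Put $\eta=K^{-C_0}/4$.

\step{1. The first contact.} Let $|y|\le\beta$ and $\|Q\|\le\eta$. For $a=a_r$, the limit maps with $y$ near $0$ move every point of $[-2,2]$ upwards by a fixed amount. So $w_0>2\ge u_0$ for large $q$, and $D<0$. For $a=-a_r$, the limit maps push the graph of $m$ strictly downwards on the closed interval $[0,2\pi]$. This graph, prolonged by constants slightly beyond its ends, is a barrier. It gives $w_0<0<u_0$, and $D>0$. By continuity there is $a_*\in(-a_r,a_r)$ with
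$$\min\{D(y,a_*,Q):\ |y|\le\beta,\ \|Q\|\le\eta\}=0 .$$
Let $(y_*,Q_*)$ be a minimizer. By (Z2) and its mirror image, $D_0(y+\beta)$ differs from $P_y(u_0(y))-P_y(w_0(y))$ by at most $\zeta$. Hence
\begin{equation}\label{almost}
D(y,a_*,Q)\ge-3\zeta\qquad\text{for }|y|\le2\beta,\quad\|Q\|\le\eta .
\end{equation}

\step{2. The gradient.} Let $L(y)$ be the derivative of $D$ with respect to $Q$ at $(y,a_*,Q_*)$, for $y\in I$. Consider the broken solution $\xi(\theta)$ of (\ref{xi}) which arrives at $w_0(y)$ for $\theta=-\pi$ and continues from $u_0(y)$. We follow it for the $\lfloor\pi/\beta\rfloor$ steps on each side. Let $X(\theta,y)=(y+\gamma t,t,\theta)\in\T^3$ be the corresponding point. Variation of constants gives
$$L(y)Q=-\int Q(X(\theta,y))\,\psi(\theta,y)\,d\theta,\qquad \psi=\exp\int_\theta^{-\pi}\omega\cdot\partial_\varphi G>0 .$$
In the two steps adjacent to $\theta=-\pi$ we have $\psi\ge1/e$. So $\partial_aD\le-1$, at all the parameter values considered, and $\|L(y)\|\ge1$. In the steps with $|y_n|\le r+\beta$ we have $\psi\ge K^{-2}$.

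By (Z1) and (E) we can take $C_0\ge3$ such that $L(y)$ has norm at most $K^{C_0}$ and is $K^{C_0}$-Lipschitz in $y$. We require this both as a functional on $\HH$ and as a functional on $C^1(\T^3)$. These bounds do not depend on $\eta$.

\step{3. Different values of $y$ have different gradients.} Identify $L(y)$ with a vector of $\HH$ and put ${\bf n}(y)=L(y)/\|L(y)\|$. We claim that
\begin{equation}\label{sep}
\|{\bf n}(y)-{\bf n}(y_*)\|\ge K^{-C}|y-y_*|,\qquad y\in I .
\end{equation}

For $y=y_*$ the broken solution is a true one. By (A) it is below $-1/2$ when $y_n$ reaches $-r$, and above $1/2$ when $y_n$ passes $r$. So there is a step $n_*$ with $|y_{n_*}|\le r+\beta$ and $|\xi_{n_*}|\le0.1$. Let $X_*=X(2\pi n_*,y_*)$, and let $\mathcal B\subset\T^3$ be the ball with center $X_*$ and small radius $R$.

For any $y\in I$ the broken solution stays in $|\xi|\le2.2$, by (\ref{almost}) and Lemma~\ref{model}(a). During step $n$,
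$$X=(y_n+\gamma t',\,t',\,\theta'),\qquad \theta'=\theta-2\pi n,\quad t'=\xi+h(\theta'),$$
and $h'$ is bounded on $[-1,1]$ uniformly in $q$. So if $X$ meets $\mathcal B$ during step $n$, the pair $(y_n,\xi_n)$ is within $CR$ of the pair at step $n_*$ of the solution for $y_*$. In that region each step raises $\xi$ by at least $\delta$, and the only jump is at least $-3\zeta$. Thus we can fix $R$, independently of $r$ and $q$, so that $X(\cdot,y)$ meets $\mathcal B$ during at most one step $n$.

Let $z\in\R^3$ be the displacement from $X_*$. During that step, the linear function $Y=z_1-\gamma z_2$ has on $\mathcal B$ the constant value
$$Y(y)=y-y_*+(n-n_*)\beta .$$
Hence $Y(y_*)=0$ and $|Y(y)|\ge|y-y_*|$. If $\mathcal B$ is not met we put $Y(y)=y-y_*$.

Let $A=C_1\log K$. Let $Q_0,Q_1$ be the periodizations of $e^{-A|z|^2}$ and $Ye^{-A|z|^2}$. From their Fourier coefficients, $\|Q_i\|\le e^{CA}$. Let $\widetilde Q_0,\widetilde Q_1$ be the same two Gaussian functions multiplied by a fixed nonnegative cut-off, supported in $\mathcal B$ and equal to $1$ on the ball of half the radius. We fix $C_1$, depending only on $R$ and $C_0$, such that
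$$\|Q_i-\widetilde Q_i\|_{C^1}\le K^{-6C_0}.$$
Put $J(y)=-L(y)\widetilde Q_0\ge0$. Then $-L(y)\widetilde Q_1=Y(y)J(y)$, and $J(y_*)\ge K^{-2}A^{-1/2}/C\ge K^{-C_0}$.

Now let $s=\|L(y)\|/\|L(y_*)\|\ge K^{-C_0}$ and $\Delta=L(y)-sL(y_*)$. If $J(y)\ge sJ(y_*)/2$, then $|\Delta\widetilde Q_1|\ge K^{-2C_0}|y-y_*|/2$. Otherwise $|\Delta\widetilde Q_0|\ge K^{-2C_0}/2$. On the other hand $|s-1|\le K^{C_0}|y-y_*|$, so the norm of $\Delta$ on $C^1$ is at most $2K^{2C_0}|y-y_*|$. Replacing $\widetilde Q_i$ by $Q_i$ therefore causes a negligible error, and $\|\Delta\|\ge K^{-C}|y-y_*|$ in $\HH$. Since $\Delta=\|L(y)\|({\bf n}(y)-{\bf n}(y_*))$, this proves (\ref{sep}).

\step{4. The contact is quadratic.} The point $Q_*$ minimizes $D(y_*,a_*,\cdot)$ on the ball and the gradient does not vanish. So $Q_*=-\eta\,{\bf n}(y_*)$. For $y\in I$ apply (\ref{almost}) to $Q=-\eta\,{\bf n}(y)$ and expand around $Q_*$:
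$$-3\zeta\le D(y,a_*,Q_*)-\left(\tfrac12\eta\|L(y)\|-K^{C_0}\eta^2\right)\|{\bf n}(y)-{\bf n}(y_*)\|^2 .$$
The factor in parentheses is at least $\eta/4$. By (\ref{sep}) and the choice of $r$,
$$D(y,a_*,Q_*)\ge\zeta^{1/100}(y-y_*)^2-3\zeta\quad\text{on }I,\qquad D(y_*,a_*,Q_*)=0 .$$
Take the second difference at $y_*$ with increment $\zeta^{1/10}$. The third derivative is at most $\zeta^{-1/100}$, so we obtain $\partial_y^2D\ge\zeta^{1/100}$ on $I_0$. On the closure of $I\setminus I_0$ we have $D\ge\zeta^{1/4}$. A change of $a$ by at most $\zeta^{1/2}$ changes $D$ by at most $\zeta^{0.49}$ in $C^2$, and $\partial_aD\le-1$. Hence
$$G_a=G_0+a_*+Q_*+(2a-1)\zeta^{1/2},\qquad a\in[0,1],$$
satisfies (C1) and (C2). Its modulus on $\Sigma_{2\sigma}$ is less than $1$ for large $q$. \qed

\bigskip
\noindent{\bf Proof of Lemma~\ref{scales}.} We remove the right endpoint from $I$. For each $j\in\Z$, an orbit has exactly one time at which $s_j:=y_n-2\pi j\in I$. We call it \emph{crossing} $j$, and $s_j$ its \emph{phase}. It separates zones $j-1$ and $j$. The phases form an orbit of an irrational rotation of $I$, regarded as a circle.

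If $|s_j-s_{j'}|\le d$ with $j\ne j'$, then $k\beta$ is within $d$ of $2\pi\Z$ for some $0<|k|\le7|j-j'|/\beta$. Since $k\beta\equiv2\pi kq\gamma$ and $q<2\pi/\beta$, the Diophantine condition gives
\begin{equation}\label{return}
|j-j'|\ge c\,\beta^2d^{-1/\tau}
\end{equation}
with $c>0$ independent of $q$.

\step{1. The parameter.} For $a=0$, (C2), (Z2) and its mirror image show that an orbit which is not high in one zone is low in the next. An orbit that exceeds $2$ never comes back. So there is a forward orbit in $|\xi|\le2$, and its limit set contains a complete one. If a complete orbit exists in $|\xi|\le2$, there is one over every $y$, and it lies between $w_M$ and $u_M$. Hence no such orbit exists for $a=1$.

The set of parameters with a complete orbit in $|\xi|\le2$ is closed. We fix its largest element $a_c<1$. For this parameter
$$D_M\ge0,\qquad w_M\uparrow W,\qquad u_M\downarrow U .$$

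\step{2. The scheme of the induction.} We construct nonempty intervals $I=J_0\supset J_1\supset\cdots$ and integers $0=M_0<M_1<\cdots$. They are related by
$$e_k=\zeta^{M_k+1},\qquad J_{k+1}=\{y\in J_k:\ D_{M_k}(y)\le2e_k\},\qquad N_{k+1}=e_k^{-1/(4\tau)} .$$
A crossing with phase in $J_i$, $i\ge1$, is said to \emph{shade}, at level $i$, the $M_i$ zones before it and the $M_i$ zones after it. We require the following.
\begin{itemize}
\item[(I$_k$)] ($k\ge1$) $J_k$ is a closed subinterval of $I_0$, $|J_k|\le e_{k-1}^{1/3}$, and $\sqrt{N_k}\le M_k\le2\sqrt{N_k}$. If $s_0\in J_k$, the zones $-M_k-1$ and $M_k$ are not shaded at any level less than $k$.
\item[(T$_k$)] ($k\ge0$) Let $s_0\in J_k\setminus J_{k+1}$. At crossing $0$, the orbit that equals $m$ at the late time of zone $-M_k-1$ lies at least $e_k$ below the orbit that equals $m$ at the early time of zone $M_k$.
\end{itemize}
By (T$_k$), an orbit that is not high in the first of these two zones is low in the second.

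By (\ref{return}), successive visits of the phase to an interval of length $3e_{k-1}^{1/3}$ are more than $N_k$ crossings apart. The numbers $N_k$ grow faster than geometrically, so
$$p:=\sum_{i\ge1}2M_i/N_i$$
is as small as we wish for large $q$. Moreover $|J_i|/\beta\le1/N_i$. By the ergodic theorem, for almost every $s_0$ the zones that are not shaded at any level have density at least $1-p$, in the past and in the future.

\medskip
\noindent\emph{Claim. Assume (I$_i$) and (T$_i$) for $i\le k$. Let $j<j'$, and suppose that no crossing between zones $j$ and $j'$ has phase in $J_{k+1}$. Suppose that, at levels $\le k$, zone $j$ is not shaded by a later crossing and zone $j'$ is not shaded by an earlier one. Then an orbit that is not high in zone $j$ is low in zone $j'$.}

\medskip
For $k=0$ apply (T$_0$) repeatedly. For $k\ge1$ let $t_1<\dots<t_l$ be the crossings between the two zones with phase in $J_k$. The hypotheses and $N_k>2M_k+1$ give
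$$j\le t_1-M_k-1<t_1+M_k\le t_2-M_k-1<\dots<t_l+M_k\le j' .$$
By (I$_k$), the intermediate zones in this list are not shaded at levels less than $k$. We pass over each $t_i$ by (T$_k$), and over the remaining stretches by the Claim for $k-1$. This proves the Claim.

It follows that $J_{k+1}$ is nonempty as soon as (I$_i$) and (T$_i$) hold for $i\le k$. Suppose it were empty. The inequalities (T$_0$),\dots,(T$_k$) involve boundedly many iterates and have a uniform margin. With a smaller margin they persist, for the same intervals, when $a$ is slightly larger than $a_c$. So does the Claim. An orbit starting at $-2$ in the middle of an unshaded zone would be low in all later unshaded zones, and would never exceed $2$. This contradicts the choice of $a_c$.

\step{3. The inductive step.} Property (T$_0$) follows from (Z2) and its mirror image. By (C1), $J_1$ is a closed subinterval of $I_0$. We shall use the following remark for all $k$. If $D_{M_k}\ge0$ and $D_{M_k}''\ge\zeta^{1/10}/2$ on $J_k\cap I_0$, then $J_{k+1}$ is an interval, and comparing its endpoints with its midpoint gives
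\begin{equation}\label{length}
|J_{k+1}|^2\le32\,e_k\zeta^{-1/10}\le e_k^{2/3} .
\end{equation}
In particular $|J_1|\le e_0^{1/3}$.

Now let $k\ge1$. Assume that everything is established at levels less than $k$, and that $|J_k|\le e_{k-1}^{1/3}$. Fix $1\le i<k$. Consider the indices $t$ such that $s_t\in J_i$ for some $s_0\in J_k$. They include $0$. They are more than $N_i$ apart, because for one fixed $s_0\in J_k$ all the corresponding phases lie in an interval of length $3e_{i-1}^{1/3}$. Each $t\neq0$ with $|t|\le3\sqrt{N_k}$ excludes at most $2M_i+3$ values of $M_k$, and the other indices exclude none in $[\sqrt{N_k},2\sqrt{N_k}]$. In total at most $Cp\sqrt{N_k}$ values are excluded. So we can choose $M_k$ satisfying (I$_k$).

Let $y=s_0\in J_k$ and consider an orbit in $\xi\ge-2$ which is not high in zone $-M_k-1$. The crossings $-M_k,\dots,-1$ have no phase in $J_k$. By the Claim for $k-1$, the orbit is low in each of the zones $-M_k,\dots,-1$ that is not shaded, at a level $i<k$, by an earlier crossing. Since $s_0\in J_i$, at most $2n/N_i$ earlier crossings can shade one of the zones $-n,\dots,-1$ at level $i$. Therefore
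\begin{equation}\label{density}
\text{the orbit is low in all but at most $pn$ of the zones }-n,\dots,-1,\qquad 1\le n\le M_k .
\end{equation}
By (Z1), its product over these $n$ zones is at most $e^{-3\Lambda n/\beta}\le\zeta^n$. Together with (Z2), this shows that the orbits lying in $[-2,m]$ at the late time of zone $-M_k-1$ fill, over $y$, an interval of length at most $e_k/2$. This interval contains $w_{M_k}(y)$. The mirror statement, which uses the Claim in contrapositive form, holds for $u_{M_k}$. These two statements give (T$_k$).

It remains to estimate $D_{M_k}''$. Let $\Phi(y,z)$ be the position over $y$ of the orbit which was at $z$ exactly $\lfloor\pi/\beta\rfloor$ steps earlier. Then
$$w_0(y)=\Phi(y,-2),\qquad w_{M_k}(y)=\Phi(y,z(y)),$$
and $z(y)\in[-2,m]$ by (\ref{density}). By (Z1) and (E), the derivatives of $\Phi$ up to order three which involve $z$ are at most $K^Ce^{-4\Lambda/\beta}$.

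To bound $z'$ and $z''$, split the orbit leading to $z(y)$ into blocks. These are the initial half zone, the zones $-M_k,\dots,-2$, and the first half of zone $-1$. Call a block good if it is the initial one or if the orbit is low in its zone. By (Z1) and (E), the map across a good block has derivatives at most $B=e^{Cb/\beta}$, and those involving the initial position are at most $e^{-3\Lambda/\beta}$. For any block the derivatives are at most $e^{C/\beta}$. Let $Z=1+|\partial_y\xi|^2+|\partial_y^2\xi|$, evaluated at the ends of the blocks. By the chain rule,
$$Z_{\rm new}\le4B^2+e^{-2\Lambda/\beta}Z\quad\text{for a good block},\qquad Z_{\rm new}\le e^{C/\beta}Z\quad\text{for any block}.$$
By (\ref{density}), the product of the coefficients of $Z$ over the last $n$ blocks is at most $e^{-\Lambda n/\beta}$. Initially $Z=1$, so at the end $Z\le8B^2$. By the choice of $b$ and $r$,
$$|w_{M_k}''-w_0''|\le K^CB^2e^{-4\Lambda/\beta}\le\zeta\quad\text{on }J_k .$$
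The same holds for $u_{M_k}$. Hence $D_{M_k}''\ge\zeta^{1/10}/2$ on $J_k$, and (\ref{length}) applies. By Step~2, $J_{k+1}$ is nonempty. The induction is complete.

\step{4. Conclusion.} The intervals $J_k$ shrink to a point $y_\infty$. There $0\le U-W\le D_{M_k}\le2e_k$ for all $k$, so $U=W$. We can let $k\to\infty$ in the product estimate that follows (\ref{density}). Along the orbit of this point, the product over the zones $-n,\dots,-1$ is at most $e^{-3\Lambda n/\beta}$. By the mirror estimate, the product over the zones $0,\dots,n-1$ is at least $e^{3\Lambda n/\beta}$. This proves (a).

For almost every $y$ no phase equals $y_\infty$, and the unshaded zones have density at least $1-p$ in both directions. Apply the Claim with $k$ large. It shows that an orbit which is not high in one unshaded zone is low in all later unshaded zones. The orbit of $W$ is a limit of orbits starting at $-2$ in the middle of unshaded zones in the remote past. So it is low in every unshaded zone. Likewise the orbit of $U$ is high in every unshaded zone, and hence $W<U$. By (Z1) the products along $W$ decay exponentially, and the ergodic theorem gives $\int\log P_y'(W(y))\,dy<0$.

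Finally let $-2\le\xi_0<U(y)$. Suppose that the orbit of $\xi_0$ is low in no unshaded zone of the future. Then it is high in all of them, and so is every orbit between it and that of $U$. By the mirror image of (Z1), the distance between these two orbits would grow exponentially. This is impossible inside $|\xi|\le2$. So the orbit is low in some unshaded zone, and then in all later ones. The same is true of every orbit between it and that of $W$. By (Z1) their distance tends to zero exponentially, and (b) follows. \qed

\end{document}
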